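\documentclass{article}
\usepackage{amsmath,amssymb}
\title{\textsf{Andrews--Curtis Groups, Property (T)\\ and\\ Expanders}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $k_0$ such that, for every
$k\geqslant k_0$ and every finitely generated group $G$, the commutator
subgroup of the group of Andrews--Curtis transformations of $k$-tuples over
$G$ has Kazhdan's property (T). For these $k$ we determine exactly when the
components of restricted Andrews--Curtis graphs of finite groups form a
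family of expanders. We also show that the lazy AC-replacement algorithm with
cumulative product returns a nearly uniform element of a normal subgroup $N$
of a black box group after $O(\log|N|)$ steps, which is optimal. For
$k\geqslant k_0$ this answers several questions of Borovik, Khukhro and
Myasnikov.
\end{abstract}

\section{Introduction}

The product replacement algorithm \cite{celler} samples from a finite group
by applying random Nielsen moves to a generating tuple. Lubotzky and Pak
\cite{LuP} showed that its speed would be explained by Kazhdan's property (T)
for ${\rm Aut}\,F_k$, and this property is now known for all $k\geqslant4$
\cite{KNO,KKN,Nitsche}.

A normal subgroup $N\lhd G$, however, is usually given only by normal
generators. One normal generator may suffice while $N$ needs about $\log|N|$
generators as a group. For this situation Borovik, Khukhro and Myasnikov
\cite{BKM} proposed a random walk which uses the moves of Andrews and Curtis
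\cite{AC}:
$$
x_i\longrightarrow x_ix_j^{\pm1},\qquad
x_i\longrightarrow x_j^{\pm1}x_i\quad(i\ne j),\qquad
x_i\longrightarrow x_i^{-1},\qquad
x_i\longrightarrow x_i^{w}.
$$
If $S$ generates $G$, the \emph{restricted Andrews--Curtis graph}
$\bar\Delta_k(G,S,N)$ has as vertices the $k$-tuples with normal closure $N$,
and as edges these moves with $w\in S$. The paper \cite{BKM} conjectures that
the walk yields a good black box for $N$, at least for some $k$, and leaves
open the problem of estimating its rate of convergence. It asks for bounds on
the diameter of $\bar\Delta_k(G,S,N)$, and it ends by asking whether the
components of these graphs are expanders.

We deduce answers from an Andrews--Curtis counterpart of property (T) for
${\rm Aut}\,F_k$. Regard the moves, with $w\in G$, as automorphisms of the
free product $G*F_k$ which fix $G$ pointwise. Let $A_k(G)$ be the group they
generate, and let $E_k(G)$ be its commutator subgroup.

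\begin{theorem}\label{th:T}
There is an absolute constant $k_0$ such that $E_k(G)$ has property {\rm(T)}
for every $k\geqslant k_0$ and every finitely generated group $G$. The group
$A_k(G)$ then has property {\rm(T)} if and only if $G/[G,G]$ is finite.
\end{theorem}

No rigidity is required of $G$, and $k_0$ does not depend on it. For
instance, $G$ may be free of rank much larger than $k$.

Throughout the paper, $c$ and $C$ denote positive absolute constants, and
generating sets are finite and non-empty. A finite graph is an
\emph{$\varepsilon$-expander} if $|\partial B|\geqslant\varepsilon|B|$ for
every set $B$ containing less than half of its vertices. Here $\partial B$
consists of the vertices outside $B$ which have a neighbour in $B$.

\begin{theorem}\label{th:expanders}
Let $k\geqslant k_0$, let $G=\langle S\rangle$ be finite, and let $N\lhd G$.
Let $\CC$ be a connected component of $\bar\Delta_k(G,S,N)$, and let $m$ be
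the number of $E_k(G)$-orbits in $\CC$.
\begin{itemize}
\item[{\rm(a)}] $\CC$ is an $\varepsilon$-expander with
$\varepsilon=c/(k|S|^{12}+m^2)$.
\item[{\rm(b)}] If $G/N$ is perfect, in particular if $N=G$, then
$m\leqslant2$. If $N$ is the normal closure of fewer than $k$ elements, then
$m=1$.
\item[{\rm(c)}] For fixed $k$ and $|S|$, a family of components is a family
of expanders if and only if $m$ is bounded on it. There are such families on
which $m$ is unbounded.
\end{itemize}
\end{theorem}

So the expander question of \cite{BKM} has a negative answer as literally
posed, but the only obstruction is of determinant type, and one spare entry
in the tuple removes it.

\begin{theorem}\label{th:algorithm}
Let $G$ be finite, let $k\geqslant k_0$ and $0<\varepsilon<1$, and let $N$ be
the normal closure of $h_1,\dots,h_k\in G$. Run the lazy AC-replacement
algorithm with cumulative product {\rm(Section~\ref{sec:walk})} from this
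tuple for
$$
t\geqslant C\Lambda k\,\bigl(k\log|N|+\log(1/\varepsilon)\bigr)
$$
steps. Here $\Lambda=|S|^{12}$ if conjugators are drawn uniformly from a
generating set $S=S^{-1}$ of $G$, and $\Lambda=1$ if they are drawn uniformly
from $G$. Then every element of $N$ is returned with probability between
$(1-\varepsilon)/|N|$ and $(1+\varepsilon)/|N|$.
\end{theorem}

A shorter tuple can be padded with identity elements. For fixed $k$, $|S|$
and $\varepsilon$ the cost is $O(\log|N|)$ group operations, however large
$G$ is. This is best possible already for cyclic groups, since $t$ operations
produce only powers of a generator with exponent at most $2^t$ in absolute
value.

Our constant $k_0$ is effective but very large. The results therefore do not
cover the short tuples used in the experiments of \cite{BKM}. Nor do they
decide the Andrews--Curtis Conjecture, which concerns the number of
components rather than their geometry.

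Section~\ref{sec:survey} discusses earlier work, and Section~\ref{sec:groups}
collects the identities we need in $A_k(G)$. Theorems~\ref{th:T},
\ref{th:expanders} and~\ref{th:algorithm} are proved in
Sections~\ref{sec:T}, \ref{sec:graphs} and~\ref{sec:walk}, respectively.

\section{Property (T) and product replacement}\label{sec:survey}

\subsection{A brief survey}

Property (T) for ${\rm Aut}\,F_k$ was proved, with computer assistance, by
Kaluba, Nowak and Ozawa for $k=5$ \cite{KNO}, by Kaluba, Kielak and Nowak for
$k\geqslant6$ \cite{KKN}, and by Nitsche for $k=4$ \cite{Nitsche}. It fails
for $k=3$ \cite{McCool}. Marcinkowski and Mizerka \cite{MM} treated product
replacement with a cumulative product. They showed that it samples a group
$N$ given by $k$ \emph{group} generators in $O(k^2\log|N|)$ steps. The
rigorous route to a normal closure has been to compute group generators first
\cite{BCFLS}, and then to apply a general sampler such as those of
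\cite{Babai,Dixon}. The resulting bounds are at least quadratic in $\log|N|$.

Borovik, Lubotzky and Myasnikov \cite{BLM} studied the connectedness of
Andrews--Curtis graphs of finite groups. Gilman and Myasnikov \cite{GM}
studied the permutation groups induced by the moves on $G^k$, which are
quotients of $A_k(G)$.

The linear analogue of Theorem~\ref{th:T} is the theorem of Ershov and
Jaikin-Zapirain \cite{EJ} that ${\rm EL}_k(R)$ has property (T) for all
finitely generated rings $R$ and all $k\geqslant3$. Indeed, the action on the
abelianised normal closure of $F_k$ maps $E_k(G)$ onto
${\rm EL}_k(\mathbb{Z}G)$. Their proof relies on Fourier analysis on the root
subgroups \cite{Kassabov}. In $E_k(G)$ the root subgroups are non-abelian
free groups.

Recently Sauer and Schesler \cite{SS}, extending a computer-free argument of
Nitsche, gave a criterion for a sequence of groups to have property (T) from
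some unspecified rank on. The transvections of $E_k(G)$ do not satisfy their
local commutator condition when $G\ne1$. Moreover, we need a threshold which
is independent of $G$.

Two ideas in our proof come from this earlier work. One is that a product of
two Laplacians with disjoint supports is positive \cite{KKN}. The other is to
use relations which make a product of two generators conjugate to one of
them, called absorption in \cite{SS}. We apply these ideas to vectors which
are already fixed by all Nielsen moves. There they work for projections
attached to whole subgroups of $G$, and not only for single generators. This
is what allows an induction on the number of generators of $G$ with $k$ held
fixed.

\subsection{Fixed vectors}

Let a group $K$ act unitarily on a Hilbert space $\HH$. We write $\HH^K$ for
the subspace of fixed vectors and $P_K$ for the orthogonal projection onto
it. The vector $P_K\xi$ is the point of least norm in the closed convex hull
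of $K\xi$. Hence
\begin{equation}\label{eq:hull}
\|\xi-P_K\xi\|\leqslant\sup_{g\in K}\|\xi-g\xi\|.
\end{equation}
The group $K$ has \emph{property} (T) if there are a finite set
$T\subset K$ and a number $\kappa>0$ such that
$\kappa\|\xi-P_K\xi\|\leqslant\max_{g\in T}\|\xi-g\xi\|$ for all vectors
$\xi$ in all unitary representations of $K$. This property passes to
quotients and to extensions \cite{BHV}.

Let $H={\rm SAut}\,F_k$ be the group generated by the $4k(k-1)$ \emph{Nielsen
transvections} $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$.
Denote by $\mathcal{N}(\xi)$ the mean of $\|\xi-g\xi\|^2$ over these
transvections. Kaluba, Kielak and Nowak show that the unnormalised Laplacian
of $H$ has spectral gap at least a constant times $k-2$. We use this in the
following form.

\begin{fact}{\rm(Kaluba, Kielak and Nowak \cite{KKN})}\label{fact:KKN}
There is a positive integer $C_0$ such that, for all $k\geqslant7$ and all
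vectors $\xi$ in all unitary representations of $H$,
$$
\|\xi-P_H\xi\|^2\leqslant C_0\,k\,\mathcal{N}(\xi).
$$
\end{fact}

We now fix
$$
\Theta=2\cdot10^6,\qquad k_1=144\,C_0\Theta,\qquad k_0=4k_1,
$$
and assume that $k\geqslant k_0$ in Sections
\ref{sec:groups}--\ref{sec:walk}.

\section{Andrews--Curtis groups}\label{sec:groups}

Let $G$ be any group and let $x_1,\dots,x_k$ be a basis of $F_k$. For
$u\in G*\langle x_j: j\ne i\rangle$ and $w\in G$, define automorphisms of
$G*F_k$ by
$$
\rho_i(u):x_i\mapsto x_iu,\quad
\lambda_i(u):x_i\mapsto u^{-1}x_i,\quad
\gamma_i(w):x_i\mapsto x_i^w=w^{-1}x_iw,\quad
\iota_i:x_i\mapsto x_i^{-1}.
$$
Each of them fixes $G$ and the other basis elements. We compose automorphisms
as functions, so that $\rho_i$, $\lambda_i$ and $\gamma_i$ are homomorphisms.
If $\alpha$ fixes $x_i$ and preserves $G*\langle x_j:j\ne i\rangle$, then
\begin{equation}\label{eq:conj}
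\alpha\rho_i(u)\alpha^{-1}=\rho_i(\alpha(u)),\qquad
\alpha\lambda_i(u)\alpha^{-1}=\lambda_i(\alpha(u)).
\end{equation}

A tuple in $G^k$ is the same thing as a retraction $\phi:G*F_k\to G$. The
group $A_k(G)$ acts on tuples on the right by $\phi\mapsto\phi\circ\alpha$,
and its generators act as the Andrews--Curtis moves.

We call $\rho_i(x_j^w)^{\pm1}$ and $\lambda_i(x_j^w)^{\pm1}$
\emph{transvections with coefficient $w$}. For $W\leqslant G$, let $E_k(W)$
be the group generated by all transvections with coefficients in $W$. Thus
$E_k(1)=H$. Lemma~\ref{lm:generation} shows that this notation agrees with
the Introduction. Put
$$
\delta_{ij}(w)=\gamma_i(w)\gamma_j(w)^{-1}\quad(i\ne j),
\qquad\text{so that}\qquad\delta_{ij}(w^{-1})=\delta_{ij}(w)^{-1}.
$$

The element $\sigma=\rho_1(x_2)\rho_2(x_1)^{-1}\lambda_1(x_2)^{-1}$ of $H$
sends $x_1$ to $x_2$ and $x_2$ to $x_1^{-1}$. Hence $H$ contains all signed
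permutations of the basis of determinant~$1$. Two consequences will be used
often. All transvections with a given coefficient are conjugate under $H$.
Also, in an expression which involves fewer than $k$ indices, any renaming of
the indices is effected by conjugation by an element of $H$.

\begin{lemma}\label{lm:generation}
\begin{itemize}
\item[{\rm(a)}] If $W=\langle S\rangle$, then $E_k(W)$ is generated by $H$
and the elements $\delta_{12}(s)$, $s\in S$. It contains $\delta_{ij}(w)$ for
all $w\in W$.
\item[{\rm(b)}] $E_k(G)$ is the commutator subgroup of $A_k(G)$. The images
of $\gamma_i(w)$ and $\iota_i$ in $A_k(G)/E_k(G)$ do not depend on $i$.
\end{itemize}
\end{lemma}

\paragraph{Proof.}
Conjugation by $\gamma_j(a)$ takes $\rho_i(x_j^w)$ to $\rho_i(x_j^{aw})$, and
conjugation by $\gamma_i(a)$ takes it to $\rho_i(x_j^{wa^{-1}})$. The same
holds for $\lambda_i$. Since $\sigma\gamma_2(w)\sigma^{-1}=\gamma_1(w)$, we
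obtain
\begin{equation}\label{eq:whitehead}
\delta_{21}(w)=\gamma_2(w)\sigma\gamma_2(w)^{-1}\sigma^{-1}
=\rho_1(x_2^w)\,\rho_2(x_1^{w^{-1}})^{-1}\,\lambda_1(x_2^w)^{-1}\,\sigma^{-1}.
\end{equation}
So $\delta_{ij}(w)\in E_k(W)$ for $w\in W$. For distinct $i,j,l$ we have
$$
\delta_{ij}(ab)=\delta_{il}(a)\delta_{ij}(b)\delta_{lj}(a),\qquad
\rho_i(x_j^w)=\delta_{jl}(w)\rho_i(x_j)\delta_{jl}(w)^{-1},
$$
and (a) follows.

Conjugation by $\gamma_l(a)$ or by $\iota_l$ permutes the transvections, so
$E_k(G)$ is normal. It contains $\delta_{ij}(w)$ and $\iota_i\iota_j$, which
gives the second claim of (b). The elements $\gamma_1(a)$ and $\iota_1$
commute with $\gamma_2(b)$ and $\iota_2$, so the quotient is abelian.
Finally, $E_k(G)$ is generated by conjugates of $\rho_1(x_3)$. This element
is a commutator, because conjugation by $\rho_2(x_3)$ takes $\rho_1(x_2)$ to
$\rho_1(x_2)\rho_1(x_3)$.\hfill$\square$

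\section{Property (T) for Andrews--Curtis groups}\label{sec:T}

In this section $E=E_k(G)$ acts unitarily on $\HH$, and $v$ always denotes a
vector in $\HH^H$. For any operator $X$, the numbers $\|Xv\|$ and
$\langle Xv,v\rangle$ do not change when $X$ is conjugated by an element of
$H$. In particular, we may rename indices in them.

\subsection{Second differences}

If two commuting unitaries move a vector $v$ only slightly, one might expect
the second difference of $v$ to be much smaller than the first. The next
lemma shows that this does not happen for our elements when $v$ is fixed
by~$H$.

\begin{lemma}\label{lm:second}
For all $v\in\HH^H$ and $w\in G$,
$$
\|(1-\delta_{12}(w))v\|\leqslant60\,\|(1-\delta_{12}(w))(1-\delta_{34}(w))v\|.
$$
\end{lemma}

\paragraph{Proof.}
Denote the norm on the right by $D$. It does not change when $w$ is replaced
by $w^{-1}$. All transvections with coefficient $w$ move $v$ by the same
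distance $e$. We shall prove that $e\leqslant20D$. The same bound then holds
for the coefficient $w^{-1}$, and \eqref{eq:whitehead} gives the lemma.

\emph{Step 1.} Put $u=x_3^w$ and $a_i=(1-\rho_i(u))v$ for $i\ne3$. These
$k-1$ vectors have norm $e$, and their inner products
$\langle a_i,a_j\rangle$, $i\ne j$, are all equal. Since
$\|\sum a_i\|^2\geqslant0$, we have
$\langle a_1,a_2\rangle\geqslant-e^2/(k-2)$. As $k\geqslant52$, this gives
$\|a_1+a_2\|\geqslant1.4\,e$.

On the other hand, $\rho_1(u)\rho_2(u)$ fixes $x_1x_2^{-1}$ and sends $x_2$
to $x_2u$. Thus
$$
\rho_1(u)\rho_2(u)=\rho_1(x_2)^{-1}\rho_2(u)\rho_1(x_2),
$$
so this product also moves $v$ by exactly $e$. Now
$$
(1-\rho_1(u)\rho_2(u))v=a_1+a_2-(1-\rho_2(u))a_1,
$$
and therefore $\|(1-\rho_2(x_3^w))a_1\|\geqslant0.4\,e$.

\emph{Step 2.} The Nielsen transvection $h:x_4\mapsto x_3x_4$ commutes with
$\rho_1(x_3^w)$, so it fixes $a_1$. By \eqref{eq:conj},
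$$
\rho_2(x_3^w)=h\,\rho_2(x_4^w)\,h^{-1}\rho_2(x_4^w)^{-1}.
$$
Hence $\rho_2(x_3^w)$ moves $a_1$ at most twice as far as $\rho_2(x_4^w)$
does. Writing $g=\rho_1(x_3^w)$ and $g'=\rho_2(x_4^w)$, we get
$$
\|(1-g)(1-g')v\|\geqslant0.2\,e.
$$

\emph{Step 3.} Put $\delta=\delta_{35}(w)$ and $\delta'=\delta_{46}(w)$. The
element $g=\delta\rho_1(x_3)\delta^{-1}$ fixes $\delta v$, so
$(1-g)v=(1-g)(1-\delta)v$. Likewise $(1-g')v=(1-g')(1-\delta')v$. Primed
elements commute with unprimed ones. Therefore
$$
(1-g)(1-g')v=(1-g)(1-g')(1-\delta)(1-\delta')v,
$$
and this vector has norm at most $4D$. So $e\leqslant20D$.\hfill$\square$

\medskip

For $W\leqslant G$ let $D_{ij}(W)=\langle\delta_{ij}(w):w\in W\rangle$. By a
\emph{test operator} we mean one of the positive contractions
$$
L(w)=\tfrac14(1-\delta_{12}(w))^*(1-\delta_{12}(w))\quad(w\in G),\qquad
Q(W)=1-P_{D_{12}(W)}\quad(W\leqslant G).
$$
If $L$ is a test operator, or a sum of test operators, then $L^{ij}$ denotes
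the same operator with the indices $1,2$ replaced by $i,j$. Operators on
disjoint pairs of indices commute.

\begin{lemma}\label{lm:test}
For every test operator $L$ and every $v\in\HH^H$,
$$
\langle Lv,L^{34}v\rangle\geqslant\frac2\Theta\,\langle Lv,v\rangle.
$$
\end{lemma}

\paragraph{Proof.}
For $L=L(w)$, Lemma~\ref{lm:second} gives the inequality with the better
constant $1/(4\cdot60^2)$.

Let $L=Q=Q(W)$ and $\eta=\|QQ^{34}v\|$. The left-hand side is $\eta^2$, and
$\langle Qv,v\rangle=\|Qv\|^2$. Since $722^2<10^6$, it suffices to show that
$\|Qv\|\leqslant722\,\eta$. For $w\in W$ we have
$1-\delta_{12}(w)=(1-\delta_{12}(w))Q$. So Lemma~\ref{lm:second} yields
\begin{equation}\label{eq:240}
\|(1-\delta_{ij}(w))v\|\leqslant240\,\eta\qquad(w\in W).
\end{equation}

We must pass from these generators to all of $D_{12}(W)$. Let $W'=[W,W]$.
Since
$\delta_{12}(a)\delta_{12}(b)\delta_{12}(ba)^{-1}=\gamma_1(aba^{-1}b^{-1})$,
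we have
$$
D_{12}(W)=\{\gamma_1(a)\gamma_2(b):a,b\in W,\ ab\in W'\}
=\{\delta_{12}(w)\gamma_1(z):w\in W,\ z\in W'\}.
$$
Let $P_i$ be the projection onto the vectors fixed by $\gamma_i(W')$. The
pair $(P_1v,P_3v)$ lies in the closed convex hull of the pairs
$(\gamma_1(z)v,\gamma_3(z)v)$, $z\in W'$. By \eqref{eq:240}, therefore,
$\|(P_1-P_3)v\|\leqslant240\,\eta$. Further, $1-P_1\leqslant Q$ and
$1-P_3\leqslant Q^{34}$, so $\|(1-P_1)(1-P_3)v\|\leqslant\eta$. The identity
$$
(1-P_1)v=(1-P_1)(1-P_3)v+(1-P_1)(P_3-P_1)v
$$
now gives $\|(1-P_1)v\|\leqslant241\,\eta$. Thus each $\gamma_1(z)$ with
$z\in W'$ moves $v$ by at most $482\,\eta$, and each element of $D_{12}(W)$
moves it by at most $722\,\eta$. Apply \eqref{eq:hull}.\hfill$\square$

\subsection{A spectral gap}

\begin{proposition}\label{prop:gap}
Let $L$ be a sum of at most $b$ test operators, where $bk_1\leqslant k$. Then
for all $v\in\HH^H$,
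$$
\dist(v,\,\HH^H\cap\ker L)^2\leqslant\Theta\,\langle Lv,v\rangle.
$$
\end{proposition}

\paragraph{Proof.}
Let $M$ be the restriction of $P_HL$ to $\HH^H$. It is a positive operator
with $\langle Mv,v\rangle=\langle Lv,v\rangle$, and its kernel is
$\HH^H\cap\ker L$. We shall prove that $M^2\geqslant M/\Theta$. The spectrum
of $M$ then avoids the interval $(0,1/\Theta)$, and the proposition follows.

Put $n=\lfloor k/2\rfloor$ and
$$
\xi_j=L^{2j-1,2j}v\quad(1\leqslant j\leqslant n),\qquad
\bar\xi=\frac1n\sum_j\xi_j.
$$
All the $\xi_j$ lie in one $H$-orbit, so $P_H\bar\xi=Mv$. A Nielsen
transvection involves two indices. It therefore fixes all but at most two of
the $\xi_j$, and it moves $\bar\xi$ by at most $4\|Lv\|/n$. We have
$n\geqslant k/3$, and $\|Lv\|^2\leqslant b\langle Lv,v\rangle$ because
$0\leqslant L\leqslant b$. Fact~\ref{fact:KKN} gives
$$
\|\bar\xi-Mv\|^2\leqslant\frac{16C_0k}{n^2}\|Lv\|^2
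\leqslant\frac{144C_0b}{k}\langle Lv,v\rangle
\leqslant\frac1\Theta\langle Lv,v\rangle.
$$

The products $\langle\xi_i,\xi_j\rangle$ with $i\ne j$ are all equal, and
they are at most $\|\xi_1\|^2$. Hence
$\|\bar\xi\|^2\geqslant\langle\xi_1,\xi_2\rangle$. Write $L=\sum_pL_p$ as a
sum of test operators. Each product $L_pL_q^{34}$ is positive, since its
factors are positive and commute. Discard the terms with $p\ne q$ and apply
Lemma~\ref{lm:test} to the others:
$$
\|\bar\xi\|^2\geqslant\sum_p\langle L_pv,L_p^{34}v\rangle
\geqslant\frac2\Theta\langle Lv,v\rangle.
$$
Consequently
$\|Mv\|^2=\|\bar\xi\|^2-\|\bar\xi-Mv\|^2\geqslant\langle Mv,v\rangle/\Theta$.
\hfill$\square$

\subsection{Many generators}

For $v\in\HH^H$, $W\leqslant G$ and $w\in G$, put
$$
d_W(v)=\dist(v,\HH^{E_k(W)}),\qquad\beta_v(w)=\|v-\delta_{12}(w)v\|.
$$

\begin{proposition}\label{prop:induction}
Let $v\in\HH^H$ and $W\leqslant G$.
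\begin{itemize}
\item[{\rm(a)}] $d_W(v)^2\leqslant\Theta\,\|Q(W)v\|^2$.
\item[{\rm(b)}] If $W=\langle S\rangle$, then
$d_W(v)^2\leqslant\Theta\,|S|^{11}\sum_{s\in S}\beta_v(s)^2$.
\item[{\rm(c)}] If $W$ is finite, then
$d_W(v)^2\leqslant\Theta\,|W|^{-1}\sum_{w\in W}\beta_v(w)^2$.
\end{itemize}
\end{proposition}

\paragraph{Proof.}
In each application of Proposition~\ref{prop:gap} below,
Lemma~\ref{lm:generation}(a) shows that $\HH^H\cap\ker L=\HH^{E_k(W)}$.
Taking $L=Q(W)$ proves (a).

(b) Put $b=\lfloor k/k_1\rfloor\geqslant4$. We show by induction on
$h\geqslant1$ that
\begin{equation}\label{eq:induction}
d_W(v)^2\leqslant\Theta^h\sum_{s\in S}\beta_v(s)^2
\qquad\text{whenever }W=\langle S\rangle\text{ and }|S|\leqslant b^h.
\end{equation}
For $h=1$ take $L=\sum_{s\in S}L(s)$. For $h>1$ split $S$ into at most $b$
parts $S_p$, each of size at most $b^{h-1}$. Put $W_p=\langle S_p\rangle$ and
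take $L=\sum_pQ(W_p)$. Since $D_{12}(W_p)\leqslant E_k(W_p)$, we get
$$
d_W(v)^2\leqslant\Theta\sum_p\|Q(W_p)v\|^2\leqslant\Theta\sum_pd_{W_p}(v)^2,
$$
and the induction hypothesis gives \eqref{eq:induction}. For the least
admissible $h$ we have $4^{h-1}\leqslant|S|$. As $\Theta<4^{11}$, it follows
that $\Theta^h\leqslant\Theta|S|^{11}$.

(c) Let $T$ be the mean of the elements $\delta_{12}(w)$, $w\in W$. The mean
of $\beta_v(w)^2$ is $2\langle(1-T)v,v\rangle$. By (a), it suffices to prove
that $Q(W)\leqslant2(1-T)$. This is an inequality in the group algebra of the
finite group $D_{12}(W)\leqslant W\times W$, so we may check it in the
irreducible representations $V\otimes V'$ of $W\times W$. By Schur's
orthogonality relations, the mean of the elements $(w,w^{-1})$ acts as $0$ if
$V\not\cong V'$. If $V=V'$, it acts as the interchange of the two factors
divided by $\dim V$. Hence every eigenvalue of $T$ other than $1$ is at most
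$1/2$. The eigenspace for $1$ consists of the vectors fixed by $D_{12}(W)$,
and the inequality follows.\hfill$\square$

\medskip

Let $\mu$ be the uniform measure either on a generating set $S$ of $G$, or on
$G$ itself if $G$ is finite. Put $\Lambda=|S|^{12}$ in the first case and
$\Lambda=1$ in the second. Let $\mathcal{D}(\xi)$ be the mean of
$\|\xi-\delta_{ij}(w)\xi\|^2$, where the pair $i\ne j$ is uniform and $w$ has
distribution $\mu$.

\begin{theorem}\label{th:poincare}
For every vector $\xi$ in every unitary representation of $E=E_k(G)$,
$$
\|\xi-P_E\xi\|^2\leqslant C\Lambda\,\bigl(k\,\mathcal{N}(\xi)+\mathcal{D}(\xi)\bigr).
$$
\end{theorem}

\paragraph{Proof.}
Put $v=P_H\xi$ and $r=\|\xi-v\|$. For all $i\ne j$ we have
$\beta_v(w)\leqslant\|\xi-\delta_{ij}(w)\xi\|+2r$. So the $\mu$-mean of
$\beta_v(w)^2$ is at most $2\mathcal{D}(\xi)+8r^2$. By
Proposition~\ref{prop:induction},
$$
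\|\xi-P_E\xi\|^2\leqslant2r^2+2d_G(v)^2
\leqslant2r^2+2\Theta\Lambda\bigl(2\mathcal{D}(\xi)+8r^2\bigr).
$$
Finally, $r^2\leqslant C_0k\mathcal{N}(\xi)$ by
Fact~\ref{fact:KKN}.\hfill$\square$

\paragraph{Proof of Theorem~\ref{th:T}.}
The right-hand side in Theorem~\ref{th:poincare} involves only finitely many
elements of $E$, so $E$ has property (T). By Lemma~\ref{lm:generation}(b),
$A_k(G)/E$ is a quotient of $\{\pm1\}\times G/[G,G]$. Hence $A_k(G)$ has
property (T) if $G/[G,G]$ is finite.

Conversely, $A_k(G)$ acts on the abelianisation of the normal closure of
$F_k$ in $G*F_k$, which is a free $\mathbb{Z}G$-module of rank $k$. Taking
determinants over the group ring of $G/[G,G]$ maps $A_k(G)$ onto
$\{\pm1\}\times G/[G,G]$. An infinite abelian group does not have
property~(T).\hfill$\square$

\paragraph{Remark.}
By \eqref{eq:induction}, the exponent $12$ may be replaced everywhere by
$1+\log\Theta/\log\lfloor k/k_1\rfloor$, which tends to $1$ as $k$ grows.

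\section{Restricted Andrews--Curtis graphs}\label{sec:graphs}

\subsection{Expanders}

The components of $\bar\Delta_k(G,S,N)$ are the orbits of $A=A_k(G)$ on its
vertices. We need one result on connectedness.

\begin{fact}{\rm(Borovik, Lubotzky and Myasnikov
\cite[Corollary~2.5]{BLM})}\label{fact:BLM}
If $G$ is finite and $N$ is the normal closure of fewer than $k$ elements,
then $\bar\Delta_k(G,S,N)$ is connected.
\end{fact}

\paragraph{Proof of Theorem~\ref{th:expanders}.}
The abelian group $A/E$ permutes the $E$-orbits in $\CC$ transitively. So
these orbits have equal size, and $A/E$ acts on them regularly through a
quotient $\bar A$ of order $m$. The group $\bar A$ is generated by the images
of $\iota_1$ and of the $\gamma_1(s)$, $s\in S$.

(a) Let $A$ act on $\ell^2(\CC)$ by $(\alpha f)(\phi)=f(\phi\circ\alpha)$.
Take $B\subset\CC$ with $|B|<|\CC|/2$, and put $f=1_B-|B|/|\CC|$. Then
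$\|f\|^2\geqslant|B|/2$. Every move $g$ of the graph satisfies
$\|f-gf\|^2\leqslant2|\partial B|$. Since $\delta_{ij}(s)$ is a product of a
move and the inverse of a move, Theorem~\ref{th:poincare} gives
$$
\|f-P_Ef\|^2\leqslant Ck|S|^{12}\,|\partial B|.
$$
The projection $P_E$ commutes with $A$, so each move displaces $P_Ef$ by at
most $(2|\partial B|)^{1/2}$. Each element of $\bar A$ is a word of length
less than $m$ in the moves and their inverses. Also $P_Af=0$. By
\eqref{eq:hull}, $\|P_Ef\|^2\leqslant2m^2|\partial B|$. Adding the two
estimates proves (a).

(b) Let $K$ be the kernel of the homomorphism $G\to\bar A$ induced by
$\gamma_1$. Each $\gamma_j$ induces the same homomorphism. A vertex
$(h_1,\dots,h_k)$ of $\CC$ is fixed by $\gamma_j(h_j)$, so all the $h_j$ lie
in $K$. Thus $K\geqslant N[G,G]$, and $m\leqslant2\,|G:N[G,G]|$. This proves
the first claim.

If $N$ is the normal closure of fewer than $k$ elements, then by
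Fact~\ref{fact:BLM} the component $\CC$ contains a vertex whose last entry
is~$1$. This vertex is fixed by $\iota_k$ and by all $\gamma_k(w)$, so
$\bar A=1$.

(c) If $m$ is bounded, apply (a). Conversely, let $\CC$ be an
$\varepsilon$-expander. Pulling sets back to $\CC$ shows that the Cayley
graph of $\bar A$ is an $\varepsilon$-expander too. Its ball of radius $r$
has at most $(2r+1)^{|S|+1}$ elements. Choose $r$, depending only on
$\varepsilon$ and $|S|$, with $(1+\varepsilon)^r>(2r+1)^{|S|+1}$. Then this
ball must contain at least half of $\bar A$, so
$m\leqslant2(2r+1)^{|S|+1}$.

For an example, let $p$ be an odd prime, $N=\mathbb{F}_p^k$ and
$G=N\rtimes\mathbb{F}_p^*$. Let $S$ consist of a basis of $N$ and a generator
of $\mathbb{F}_p^*$. The vertices are the bases of $N$, and the graph is
connected. Transvections preserve the determinant of a basis, so
$m\geqslant p-1$.\hfill$\square$

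\subsection{Diameters}

\begin{corollary}\label{cor:diameter}
Let $G=\langle S\rangle$ be finite and $N\lhd G$. Suppose that $G/N$ is
perfect, or that $N$ is the normal closure of fewer than $k$ elements. Then
every component of $\bar\Delta_k(G,S,N)$ has diameter at most
$$
Ck^2|S|^{12}\log|N|.
$$
\end{corollary}

\paragraph{Proof.}
A component has at most $|N|^k$ vertices. By Theorem~\ref{th:expanders}, its
balls grow by a factor of at least $1+c/(k|S|^{12})$ at each step, until they
contain half of the vertices. Two balls of that size either meet or are
adjacent.\hfill$\square$

\medskip

In particular, let $G$ be a finite simple group. For fixed $k$ and $|S|$, the
connected graph $\bar\Delta_k(G,S,G)$ has bounded degree and $|G|^k-1$
vertices. So its diameter has order exactly $\log|G|$, for \emph{every}
generating set $S$. The earlier estimate in \cite{BKM} contains the diameter
of the Cayley graph of $(G,S)$ as a factor.

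\section{Random walks on Andrews--Curtis graphs}\label{sec:walk}

\subsection{The AC-replacement algorithm}

Let $G$ be finite, and let $\mu$ be uniform on $G$ or on a generating set
$S=S^{-1}$. The algorithm of \cite[Section~4.1]{BKM} keeps a tuple
$(x_1,\dots,x_k)$, initially $(h_1,\dots,h_k)$, and a cumulative product
$x_0$, initially~$1$. One step runs as follows.
\begin{itemize}
\item Choose $i\ne j$ uniformly. With probability $1/2$ put $w=1$, and
otherwise draw $w$ from $\mu$.
\item Multiply $x_i$ by $(x_j^w)^{\pm1}$, choosing the sign and the side
uniformly.
\item Replace $x_0$ by $x_0x_i$.
\end{itemize}
The output is $x_0$. In the \emph{lazy} version, each step is skipped with
probability~$1/2$.

Adjoin a free generator $x_0$ to $G*F_k$, and let $E=E_k(G)$ fix it. Put
$$
\tau_i=\rho_0(x_i),\qquad\hat E=\langle E,\tau_1,\dots,\tau_k\rangle.
$$
Then $\alpha\tau_i\alpha^{-1}=\rho_0(\alpha(x_i))$ for $\alpha\in E$. A step
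of the algorithm is the action of an element $s=g\tau_i$, where $g$ is a
transvection which changes $x_i$.

\subsection{The cumulative product}

The next lemma deals with $x_0$. For ordinary product replacement, the
corresponding spectral gap is due to Marcinkowski and Mizerka \cite{MM}.

\begin{lemma}\label{lm:cumulative}
Let $\hat E$ act unitarily on $\HH$. For $v\in\HH^E$ and
$1\leqslant i\leqslant k$,
$$
\|v-P_{\hat E}v\|\leqslant\|v-\tau_iv\|.
$$
\end{lemma}

\paragraph{Proof.}
The vectors $a_i=(1-\tau_i)v$ lie in one $H$-orbit. Let $e$ be their norm and
$\bar a$ their mean. For $i\ne j$ the element
$\tau_j^{-1}\tau_i=\rho_0(x_j^{-1}x_i)$ is conjugate to $\tau_i$ under $H$.
So $\|a_i-a_j\|=e$, that is, ${\rm Re}\,\langle a_i,a_j\rangle=e^2/2$. It
follows that $\|\bar a\|^2\geqslant e^2/2$.

An element of $E$ which fixes $x_i$ also fixes $a_i$. Hence every Nielsen
transvection, and every element of $D_{12}(G)$, moves $\bar a$ by at most
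$4e/k$. Put $z=P_H\bar a$ and $r=4e\sqrt{C_0/k}$. Fact~\ref{fact:KKN} gives
$\|\bar a-z\|\leqslant r$, and then \eqref{eq:hull} gives
$\|Q(G)z\|\leqslant4e/k+r\leqslant2r$. By
Proposition~\ref{prop:induction}(a),
$$
\|\bar a-P_E\bar a\|^2\leqslant(r+2r\sqrt\Theta)^2\leqslant9\Theta r^2
=\frac{k_1}{k}\,e^2\leqslant\frac{e^2}4.
$$
Thus $\|P_Ea_1\|^2=\|P_E\bar a\|^2\geqslant e^2/4$.

Let $M$ be the restriction of $P_E(1-\tau_1)$ to $\HH^E$. It is self-adjoint,
because $\tau_1^{-1}$ is conjugate to $\tau_1$ under $H$. We have
$\langle Mv,v\rangle=e^2/2$, so $M$ is positive with kernel $\HH^{\hat E}$.
We have just shown that $M^2\geqslant M/2$. Therefore
$\|v-P_{\hat E}v\|^2\leqslant2\langle Mv,v\rangle=e^2$.\hfill$\square$

\paragraph{Proof of Theorem~\ref{th:algorithm}.}
Let $\Omega$ be the $E$-orbit of $(h_1,\dots,h_k)$, and let
$X=N\times\Omega$. The group $\hat E$ contains all the elements
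$\rho_0(x_j^w)$, and the conjugates $h_j^w$ generate $N$. So $\hat E$ is
transitive on $X$.

Let $f\in\ell^2(X)$ have sum zero. Denote by $\mathcal{E}(f)$ the mean of
$\|f-sf\|^2$ over a random step $s$, and by $\mathcal{T}(f)$ the mean of
$\|f-\tau_if\|^2$ over $i$. Lemma~\ref{lm:cumulative}, applied to $P_Ef$,
shows that $\|f\|\leqslant3\|f-P_Ef\|+\|f-\tau_if\|$ for every $i$. With
Theorem~\ref{th:poincare} this gives
\begin{equation}\label{eq:three}
\|f\|^2\leqslant C\Lambda k\,\bigl(\mathcal{N}(f)+\mathcal{D}(f)+\mathcal{T}(f)\bigr).
\end{equation}

We claim that each of the three means is at most $C\mathcal{E}(f)$. An
element and its inverse displace $f$ equally, and
$\|f-g_1\cdots g_nf\|^2\leqslant n\sum_p\|f-g_pf\|^2$. So it suffices to
write the random elements concerned as words of bounded length in random
steps and their inverses. The distribution of each letter must be bounded by
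a constant times that of $s$.

For uniformly chosen distinct $i,j,l$, consider the steps
$$
s_0=\rho_i(x_j)\tau_i,\qquad s_1=\rho_l(x_i)\tau_l,\qquad s_2=\rho_l(x_j)\tau_l.
$$
The distribution of each is at most $8$ times that of $s$. The element
$s_1s_2^{-1}=\rho_l(x_ix_j^{-1})$ commutes with $\tau_i$, so by
\eqref{eq:conj}
$$
s_0s_1s_2^{-1}s_0^{-1}=\rho_l(x_i).
$$
The same computation works with $\lambda_l$ in place of $\rho_l$. This bounds
$\mathcal{N}(f)$. Next, $\tau_l=\rho_l(x_i)^{-1}s_1$ bounds $\mathcal{T}(f)$.
The identity $g=(g\tau_i)\tau_i^{-1}$ then bounds the mean of $\|f-gf\|^2$
over transvections $g$ with coefficient drawn from $\mu$. As $\mu$ is
symmetric, \eqref{eq:whitehead} bounds $\mathcal{D}(f)$. The claim is proved,
and \eqref{eq:three} becomes
$\|f\|^2\leqslant C\Lambda k\,\mathcal{E}(f)$.

The transition operator $R$ of the lazy walk is the mean of the operators
$(1+s)/2$. It preserves both the constants and the functions with sum zero.
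By convexity and the parallelogram law,
$$
\|Rf\|^2\leqslant\|f\|^2-\tfrac14\mathcal{E}(f)
\leqslant\Bigl(1-\frac{c}{\Lambda k}\Bigr)\|f\|^2.
$$
Apply $R^t$ to $f=1_{\{y\}}-1/|X|$, where $y\in X$. We find that the
probability of being at $y$ after $t$ steps differs from $1/|X|$ by at most
$\exp(-ct/(2\Lambda k))$. Since $|X|\leqslant|N|^{k+1}$, this is at most
$\varepsilon/|X|$ for $t$ as in the theorem. Summing over $\Omega$ gives the
assertion about $x_0$.\hfill$\square$

\section{Open questions}

The group $E_k(G)$ maps onto ${\rm SAut}\,F_k$, so Theorem~\ref{th:T} is
false for $k=3$. Our argument needs a large $k$ in
Proposition~\ref{prop:gap}, where the error term has order $1/k$.

\begin{question}
\textsf{Does $E_k(G)$ have property {\rm(T)} for all $k\geqslant4$ and all
finitely generated groups $G$?}
\end{question}

\begin{question}
\textsf{For a fixed $k$, can $|S|^{12}$ be replaced by $|S|$ in
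Theorem~\ref{th:poincare}?}
\end{question}

\end{document}
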